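\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\nn}[1]{\Vert #1\Vert_2}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\M}{\mathscr M}
\newcommand{\N}{\mathscr N}
\newcommand{\A}{\mathscr A}
\newcommand{\G}{\mathscr G}
\newcommand{\Kk}{\mathfrak K}
\newcommand{\LF}{L(\mathbb F_\infty)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{An Obstruction to Free Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a dimension-free inequality satisfied by every self-adjoint tuple $x_1,\dots,x_d$ in a free group factor: if $\sum x_i^2\le1$, then the crossing moment $\sum\tau(x_ix_jx_ix_j)$ is bounded by a constant times a fixed power of $\Vert\sum x_i\otimes x_i^{op}\Vert_{\min}$. It follows that for every $q\neq0$ and all large finite $d$, the $q$-Gaussian factor $\Gamma_q(\mathbb R^d)$ does not embed into a free group factor. In fact, its generators are at Wasserstein distance of order $\sqrt d$ from every push-forward of a semicircle law. We also obtain a uniform version of solidity for free group factors, and a cubulated hyperbolic group whose factor embeds into no free group factor.
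\end{abstract}
\maketitle

\section{Introduction.}

\subsection{Images of the semicircle law.}
Every probability measure on $\mathbb R^d$ is the image of a Gaussian measure under a measurable map. Guionnet and Shlyakhtenko \cite{GS} began the study of the free analog of this fact. In their terminology, a \emph{transport} from the semicircle law to a non-commutative law is a tuple with that law in the von Neumann algebra of a semicircular family. If we allow any number of semicircular variables, a transport to the law of $x$ exists exactly when $W^*(x)$ embeds into $\LF$. (Our embeddings are unital and preserve the trace.)

Transport to small perturbations of the semicircle law was constructed in \cite{GS}, and transport to free Gibbs laws with suitable convex potentials in \cite{DGS,JLS}. We are concerned with the limits of this theory. The recently announced isomorphism of the free group factors \cite{OAI}, which we do not use, shows that measurable functions of semicircular variables are far more flexible than smooth ones. An obstruction to transport should therefore assume no regularity of the map.

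\subsection{The $q$-Gaussian laws.}
The natural test case is the $q$-Gaussian family $X_1,\dots,X_d$, $-1<q<1$, of Bo\.zejko and Speicher \cite{BS}. It generates a factor $\Gamma_q(\mathbb R^d)$, which is a free group factor when $|q|<q_0(d)$ \cite{GS}. For every $q$ and finite $d$, the law has Lipschitz conjugate variables and a free Gibbs potential \cite{MS}. The factor has the Haagerup property and the complete metric approximation property, and is strongly solid \cite{Avsec}. So the usual hereditary properties of $\LF$ do not distinguish it from a subalgebra of $\LF$.

More is known for $d=\infty$. Building on \cite{BCKW}, Caspers \cite{Caspers} showed that $\Gamma_q(\ell^2)$ is not a free group factor for $q\ne0$ (see also \cite{DP}), and Ding and Yang \cite{DY} showed that it remembers $q$. These proofs rest on the failure of an Akemann--Ostrand property, and need infinitely many generators. The case of finitely many generators, outside the perturbative range, is recorded as open in \cite{DY}.

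\subsection{The main results.}
For a self-adjoint tuple $x=(x_1,\dots,x_d)$ in a tracial von Neumann algebra, put
\[
\Cr(x)=\sum_{i,j}\tau(x_ix_jx_ix_j),\qquad
\eps(x)=\Big\Vert\sum_i x_i\otimes x_i^{op}\Big\Vert_{\min}.
\]
Both numbers depend only on the law of $x$.

\begin{thm}[Crossing inequality]\label{thm:main}
There are absolute constants $C_0>0$ and $\kappa\in(0,1)$ such that, for every $d$ and all self-adjoint $x_1,\dots,x_d\in\LF$ with $\sum x_i^2\le1$,
\[
|\Cr(x)|\le C_0\,\eps(x)^\kappa .
\]
\end{thm}

Since the constants do not depend on $x$, the inequality also excludes approximate transport. Let $d_W$ be the quadratic Wasserstein distance of Biane and Voiculescu \cite{BV}.

\begin{thm}\label{thm:q}
There is an absolute constant $C_1$ such that, if $|q|(1-|q|)^2\ge C_1d^{-\kappa/2}$, then every self-adjoint $d$-tuple $Y$ in $\LF$ satisfies
\[
d_W(X,Y)\ge\tfrac1{64}|q|(1-|q|)^{3/2}\sqrt d .
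\]
In particular, for each $q\neq0$ and all sufficiently large finite $d$, the factor $\Gamma_q(\mathbb R^d)$ does not embed into any free group factor.
\end{thm}

Thus the number $q_0(d)$ of \cite{GS} must tend to zero at least like a power of $d$. This remains so if one gives up monotonicity, regularity and invertibility of the transport.

Call a family of unitaries $a=(a_1,\dots,a_m)$ \emph{symmetric} if taking adjoints permutes it, and put $\gamma(a)=1-\Vert\frac1m\sum a_i\otimes\bar a_i\Vert_{\min}$. Ozawa's solidity theorem \cite{Ozawa} implies that two families in $\LF$ with positive $\gamma$ cannot commute. We make this uniform.

\begin{thm}\label{thm:solid}
There is an absolute constant $c_0>0$ such that all symmetric families of unitaries $(a_i)_{i\le m}$ and $(b_j)_{j\le m'}$ in $\LF$ satisfy
\[
\Big(\frac1{mm'}\sum_{i,j}\nn{a_ib_j-b_ja_i}^2\Big)^{1/2}\ge c_0\,\gamma(a)\gamma(b).
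\]
\end{thm}

\begin{thm}\label{thm:hyp}
There is a finite non-positively curved square complex whose fundamental group $\Gamma$ is hyperbolic and such that $L(\Gamma)$ does not embed into any free group factor.
\end{thm}

All four theorems hold with $\LF$ replaced by any inductive limit of its subalgebras (Corollary \ref{cor:W}). For instance, $L(\mathbb F_2\times\mathbb F_2)$ does not embed into an inductive limit of free group factors.

\subsection{The amenable case, and the idea of the proof.}
Let $\Phi(\xi)=\sum x_i\xi x_i$, so that $\Cr(x)=\sum\ip{x_j,\Phi(x_j)}$. In an amenable algebra $\Phi$ has norm at most $\eps(x)$ on $L^2$, and hence $|\Cr(x)|\le\eps(x)$. In general this bound on $\Phi$ holds only on the coarse bimodule. For $q$-Gaussians, the discrepancy between the two norms is behind \cite{Nou} and \cite{BCKW}.

A free group factor has a path of bimodules joining the trivial bimodule to the coarse one, and the tangent directions to this path are coarse. This is the structure used in Popa's and Peterson's proofs of solidity \cite{Popa,Peterson}. The difficulty here is that $x$ may depend on the semicircular generators at arbitrarily many scales, so we cannot afford an error of size $\eps(x)$ at each scale. We need a monotone quantity.

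We obtain one by maximizing a penalized crossing moment over compressions of $x$ of finite trace. A guiding picture is a square complex whose links are dense, in the spirit of Garland \cite{Garland}, being cut along the tracks of a map to a tree \cite{Dunwoody}. When $\eps(x)$ is small, a track crosses most squares near a corner, and these squares can be saved by splitting the corner vertex in two. The operator $A$ below plays the role of the links, and a trace norm term in our functional rewards the splitting. The picture is not used in the proof.

\subsection{Organization of paper.}
Section \ref{sec:not} sets up the deformation. Theorem \ref{thm:main} is proved in \S\ref{sec:proof}, and the other theorems are deduced in \S\ref{sec:app}. We end with some questions.

\section{Notation and a Family of Representations.}\label{sec:not}

\subsection{Conventions.}
Tuples are viewed as columns, and $\nn\cdot$ of a tuple or matrix is the $\ell^2$-sum of the $L^2$-norms of its entries. For a single element $\zeta$ we write $y\zeta=(y_i\zeta)_i$ and $\zeta y=(\zeta y_i)_i$. We put
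\[
\Vert b\Vert_{rc}=\max\Big(\Big\Vert\sum b_ib_i^*\Big\Vert,\Big\Vert\sum b_i^*b_i\Big\Vert\Big)^{1/2}.
\]
Unital completely positive maps preserve the condition $\sum x_i^2\le1$ and do not increase $\eps(x)$.

\subsection{Reduction to polynomials.}
Realize $\LF$ as the free Gaussian algebra $W^*(S_1,S_2,\dots)$ \cite{VDN}. Second quantizations of strict contractions of finite rank are unital completely positive maps. They approximate the identity pointwise in $L^2$, and by ultracontractivity \cite{Biane} their ranges lie in the norm closure of the polynomials. After a norm approximation and a rescaling, it therefore suffices to prove Theorem \ref{thm:main} for $x=P(S_1,\dots,S_n)$, where $P$ is a tuple of self-adjoint polynomials. We fix such a tuple, with
\[
\sum x_i^2\le1,\qquad\eps(x)\le\delta^2,
\]
and set $M=W^*(S_1,\dots,S_n)$. The letter $K$ denotes constants which are independent of the parameters $T,t,\rho$ introduced below, but may depend on everything else.

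\subsection{The tuples $x^T$.}
The full Fock space over $\mathbb R^n\oplus\ell^2$ factors as $\Kk\otimes L^2(M)$, where $\Kk$ is spanned by the vacuum $\Omega$ and the words ending with a letter from $\ell^2$. The commutant of the right action of $M$ is $\M_0=B(\Kk)\bar\otimes M$, whose semifinite trace we again denote by $\tau$. Let $S'_1,\dots,S'_n$ be the left field operators of orthonormal vectors of $\ell^2$, and define
\[
x^T=P\big(e^{-T}S+\sqrt{1-e^{-2T}}\,S'\big)\in\M_0^d,\qquad T\in[0,\infty].
\]
This is a norm continuous path of $*$-homomorphic images of $x$.

Let $\tilde M=W^*(S,S'')=M*M$, and let $\alpha_t$ be the rotation with $\alpha_t(S)=\cos t\,S+\sin t\,S''$. Put $\N_0=B(\Kk)\bar\otimes\tilde M$. We extend $\alpha_t$ to $\N_0$ by the identity on $B(\Kk)$, and write $E:\N_0\to\M_0$ for the conditional expectation.

\begin{lem}\label{lem:path}
(i) We have $x^\infty\in B(\Kk)^d$. Each $x^T$ is at $L^2$-distance at most $K$ from a $*$-homomorphic image of $x$ in $B(\Kk)^d$.

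(ii) We have $\nn{\alpha_t(x^T)-x^T}\le Kt$ and $\nn{E\alpha_t(x^T)-x^T}\le Kt^2$.

(iii) For $0\le t<\pi/2$ there is a right $M$-modular isometry $j:\Kk\otimes L^2(\tilde M)\to\Kk\otimes L^2(M)$ which intertwines $\alpha_t(x^T)$ with $x^{T-\log\cos t}$.
\end{lem}

\begin{proof}
Let $p_\Omega$ be the projection onto $\mathbb C\Omega$. The operator $S_k$ acts as $p_\Omega\otimes S_k$ plus an element of $B(\Kk)$, while $S_k'\in B(\Kk)$. Their compressions by $1-p_\Omega$ are the field operators on a multiple of the Fock space. These belong to $B(\Kk)$, and differ from $S_k,S'_k$ by operators with supports of finite trace. This gives (i). It also shows that $\alpha_t(x^T)-x^T$ is a trigonometric polynomial with coefficients bounded in $L^2$. Since $E\alpha_t$ is even in $t$ on $\M_0$, (ii) follows.

For (iii), rotate the letters from $\mathbb R^n$ in $\Kk$ by the angle $t$. Concatenation of words then embeds $\Kk\otimes L^2(\tilde M)$ into the Fock space over $\mathbb R^n\oplus(\mathbb R^n\oplus\ell^2)$. It intertwines $\alpha_t(x^T)$ with the value of $P$ at
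\[
e^{-T}\cos t\,S+e^{-T}\sin t\,S''+\sqrt{1-e^{-2T}}\,S'.
\]
Now apply a suitable orthogonal map $\mathbb R^n\oplus\ell^2\to\ell^2$.
\end{proof}

\subsection{Ultrapowers and the basic estimate.}
Let $\M\subset\N$ be the tracial ultrapowers of $\M_0\subset\N_0$. Thus $L^2(\N)$ is the separated completion of the bounded sequences whose supports have uniformly bounded trace, and $\N$ is the semifinite algebra that these sequences generate. Every bounded sequence defines an element of $\N$, and $E$ and $\alpha_t$ extend to $\N$. Write $\xi^\perp=\xi-E\xi$ and $L^2_0=L^2(\N)\ominus L^2(\M)$.

From now on we write $x$ for $x^T$ when $T$ is fixed, and $\Phi(\xi)=\sum x_i\xi x_i$. For $b\in\M^d$ and $\xi\in L^2_0$,
\begin{equation}\label{eq:T}
\Big\Vert\sum x_i\xi b_i\Big\Vert_2,\ \Big\Vert\sum b_i\xi x_i\Big\Vert_2\ \le\ \delta\Vert b\Vert_{rc}\nn\xi .
\end{equation}
Indeed, $L^2(\N_0)\ominus L^2(\M_0)$ is a multiple of the coarse $\M_0$-bimodule, and Haagerup's Cauchy--Schwarz inequality \cite[Ch.~7]{Pisier} states that
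\[
\Big\Vert\sum a_i\otimes\bar b_i\Big\Vert_{\min}^2\le\Big\Vert\sum a_i\otimes\bar a_i\Big\Vert_{\min}\Big\Vert\sum b_i\otimes\bar b_i\Big\Vert_{\min}.
\]
The last factor is at most $\Vert b\Vert_{rc}^2$, and the resulting estimate passes to the ultrapower. Clearly \eqref{eq:T} also holds with $x$ replaced by $V^*xV$, for any contraction $V\in\M$.

\subsection{Derivatives.}
Call $X\in\M$ \emph{differentiable} if $(\alpha_t(X)-X)/t$ converges in $L^2$ as $t\to0$. The limit $\partial X$ lies in $L^2_0$. Differentiable elements form a $*$-algebra, which is closed under holomorphic functional calculus and contains $B(\Kk)$ and the $x_i$.

If $X\in\M\cap L^2$ and $\nn{\alpha_t(X)^\perp}\le Lt$ for small $t$, then $X$ is differentiable and $\nn{\partial X}\le L$. To see this, let $X_k$ be the component of $X$ in the ultrapower of the $k$-th Wigner chaos. Then $\nn{E\alpha_t(X)}^2=\sum\cos^{2k}t\,\nn{X_k}^2$, so that $X=\sum X_k$ and $\sum k\nn{X_k}^2\le L^2$. Each $\alpha_t(X_k)$ is a trigonometric polynomial with $\nn{\alpha_t(X_k)-X_k}^2\le kt^2\nn{X_k}^2$, and dominated convergence applies.

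\section{Proof of the crossing inequality.}\label{sec:proof}

\subsection{The functional, and an outline of the proof.}
Fix a sign $\pm$ and $0<\mu\le1/2$, and put
\[
\theta=\mu^m,\qquad\nu=\frac\mu{24},\qquad\beta=\frac{\theta\mu}{100},\qquad\lambda=\frac{\theta\beta}{100},\qquad\delta=\lambda^3 .
\]
The letter $C$ denotes an absolute power of $1/\mu$ which does not depend on $m$. For example, $\theta/\beta\le C$ and $\theta^2/\lambda\le C$. The absolute constant $m$ is chosen so large that $C\theta^{1/3}\le\mu/1000$ for the finitely many $C$ that occur. Finally, $\rho\in(0,1]$ is an auxiliary parameter. It is taken small after everything else has been fixed, and will tend to zero.

For a contraction $V\in\M\cap L^2$ set
\[
w=V^*V,\qquad e=VV^*,\qquad y_i=V^*x_iV,\qquad D=\sum y_i^2\le w .
\]
Define $d\times d$ matrices $A=A^*$ and $B$, a $2d\times d$ matrix $\A$, and a column $z$ by
\[
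(A\xi)_j=\sum_iy_iy_j\xi_i,\qquad(B\xi)_j=\sum_ix_iVy_j\xi_i,\qquad\A=\binom{A}{\sqrt\rho\,B},\qquad z=\A y .
\]
By Cauchy--Schwarz, $A$ and $B$ are contractions. Moreover,
\begin{equation}\label{eq:HS}
\Cr(y)=\tau(y^*Ay),\qquad z^*z\le2D,\qquad\sum_i(\A^*\A)_{ii}\le2D .
\end{equation}
For a contractive column $u=\binom{u^1}{u^2}\in\M^{2d}$, put $Q=\beta D+\frac\lambda2w$ and
\begin{multline*}
J(V,u)=\pm\Cr(y)-\mu\tau(D)-\nu\tau(D^2)-\lambda\tau(w+w^2)\\
+2\theta\re\tau(u^*z)+\tau((1-u^*u)Q).
\end{multline*}
Let $F(T)$ be the supremum of $J$ over pairs $(V,u)$ with entries in $\M_0$.

We shall see that $F(0)$ essentially dominates $\pm\Cr(P(S))$, while $F$ vanishes for large $T$. The main point is that $F$ is almost non-decreasing (Proposition \ref{prop:mono}). To prove it, we take a maximizer at time $T$, derive operator inequalities from its optimality, and show that it is differentiable. We then rotate it by $\alpha_t$ and correct the result to obtain a competitor at a later time.

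\subsection{Existence of maximizers.}
Note that $J$ depends on $V$ only through the \emph{data} $w$, $y_i$ and $x_iV$.

\begin{lem}\label{lem:F}
(i) The function $F$ is finite and continuous, $F(0)\ge\pm\Cr(P(S))-2\mu$, and $F(T_1)=0$ for some $T_1<\infty$ independent of $\rho$.

(ii) Let $Y\in\N\cap L^2$ satisfy $E(Y^*Y)\le1$. For every $u$, the value of $J$ at the data
\[
E(Y^*Y),\qquad E(Y^*\alpha_t(x_i)Y),\qquad E(\alpha_t(x_i)Y)
\]
is at most $F(T-\log\cos t)$. In particular, $J\le F(T)$ on $\M$.

(iii) The value $F(T)$ is attained in $\M$, at a pair with $\tau(w)\le K$.
\end{lem}

\begin{proof}
(i) By \eqref{eq:HS}, $J\le2\tau(D)-\frac\lambda2\tau(w)$. The $B(\Kk)$-bimodule $L^2(\M_0)$ is a multiple of the coarse one, so Lemma \ref{lem:path}(i) gives $\tau(D)\le2\delta^2\tau(w)+K$. By norm continuity at $T=\infty$, the term $K$ can be omitted for large $T$, and then $F(T)=0$. In general we may restrict the supremum to $\tau(w)\le K$, where $J$ is Lipschitz in $x$ for the operator norm. For the bound on $F(0)$, take $V=p_\Omega\otimes1$ and $u=0$.

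(ii) Suppose first that $Y\in\N_0$ and $u\in\M_0^{2d}$. Let $j_0$ be the inclusion of $\Kk\otimes L^2(M)$ in $\Kk\otimes L^2(\tilde M)$. The value in question is the value of $J$ at time $T-\log\cos t$ on $V=jYj_0$ and the column $(u^1,jj_0u^2)$. The general case follows by approximation. The constraint is restored by multiplying the approximants on the right by $\max(1,E(Y^*Y))^{-1/2}$.

(iii) Let $(V,u)$ be the class of a maximizing sequence. Take a continuous $0\le\chi\le1$ which vanishes on $[0,s]$ and equals $1$ on $[2s,1]$. Along the sequence, replacing $V$ by $V\chi(w)$ does not decrease the sum of the terms of $J$ that are linear in $w$, and changes the others by at most $K\sqrt s$. The truncated sequence has supports of bounded trace, so $J(V\chi(w),u)\ge F(T)-K\sqrt s$. Let $s\to0$.
\end{proof}

\subsection{The first-order conditions.}
For a pair $(V,u)$, put
\[
H_{ij}=y_i(u^1_j)^*,\qquad H^\flat=(H_{ji})_{i,j},\qquad g_i=\sum_j(y_jH_{ij}+H_{ji}y_j).
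\]
The derivative of $\tau(u^{1*}Ay)$ in a direction $\dot y$ is then $\tau(u^{1*}A\dot y)+\sum\tau(g_i\dot y_i)$. Also, $b=\A^*u$ satisfies
\begin{equation}\label{eq:b}
\sum b_ib_i^*\le2D,\qquad\Vert b\Vert_{rc}\le2
\end{equation}
by \eqref{eq:HS}, and the same is true of $Au^1$.

\begin{lem}\label{lem:EL}
Let $(V,u)$ be a maximizer and $N=(z^*z)^{1/2}$. Then $z=uN$, and $u$ is isometric on the support of $w$. Moreover:
\begin{gather}
w\le\frac{2\theta}\lambda N,\qquad D\le CN,\qquad D\le C(\theta N+N^2);\label{eq:DN}\\
\Vert H^\flat\Vert\le C,\qquad\sum g_ig_i^*+\sum g_i^*g_i\le CD,\qquad\Vert yu^{2*}\Vert\le C\sqrt\rho;\label{eq:g}\\
\lambda\nn{V^*\xi}\le C\nn{V^*x\xi}+K\sqrt\rho\,\nn\xi\qquad(\xi\in L^2(\N)).\label{eq:Vx}
\end{gather}
\end{lem}

\begin{proof}
By optimality, $u$ maximizes $u'\mapsto\re\tau(u'^*(\theta z-uQ))$ over contractions. Hence, with $\Lambda=|\theta z-uQ|$,
\[
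\theta z-uQ=u\Lambda,\qquad u^*u\Lambda=\Lambda .
\]
For the moment define $N=(\Lambda+Q)/\theta$. Then $z=uN$, the support of $N$ is that of $w$, and the first two inequalities of \eqref{eq:DN} hold.

Inverting $N$ on its support, put $\Pi=yN^{-1}y^*\in M_d(\M)$. We have $\Vert\Pi\Vert\le\theta/\beta$, and $\sum\Pi_{ii}=V^*\Phi(VN^{-1}V^*)V\le2\theta/\lambda$. Furthermore $yu^*=\Pi\A^*$. This gives the last bound of \eqref{eq:g}, as well as $H_{ij}=\sum_k\Pi_{ik}y_jy_k$. Cauchy--Schwarz applied to
\[
\sum_{i,j}\ip{\xi_j,H_{ij}\xi'_i}=\sum_{i,j,k}\ip{\Pi_{ki}\xi_j,y_jy_k\xi'_i}
\]
yields
\begin{equation}\label{eq:flip}
\Vert H^\flat\Vert^2\le\Big\Vert\sum_i(\Pi^2)_{ii}\Big\Vert\le C/\theta .
\end{equation}
Since $\sum_{i,j}H_{ij}^*H_{ij}\le\Vert\Pi\Vert^2D$ and $\sum_{i,j}H_{ij}H_{ij}^*\le D$, we also get
\begin{equation}\label{eq:g0}
\sum g_ig_i^*,\ \sum g_i^*g_i\ \le\ (1+\Vert\Pi\Vert+\Vert H^\flat\Vert)^2D .
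\end{equation}

Now vary $V$ along $V(1-sp)$, where $0\le p\le1$. Then $\dot y=-py-yp$ and $\dot w=-pw-wp$. The derivative of $J$ has the form $-2\tau(p\Xi)$, and optimality gives $\Xi\ge0$. We list the contributions to $\Xi$.
\begin{itemize}
\item The crossing moment contributes $\pm4y^*Ay$.
\item Inserting $p$ next to $u^*$ on the right of $z$, and on either side of $Q$ in $-\tau(u^*uQ)$, contributes $\re u^*(\theta z-uQ)=\Lambda$.
\item The other insertions in $z$ contribute at most $C\theta^{1/2}D+K\sqrt\rho\,w$, by \eqref{eq:b}, \eqref{eq:flip} and \eqref{eq:g0}.
\item All remaining terms contribute at most $-2(\mu-\beta)D-\frac\lambda2w$.
\end{itemize}
For small $\rho$ we obtain
\begin{equation}\label{eq:opt}
\mu D+\frac\lambda4w\le\Lambda\pm4y^*Ay\le\Lambda+\frac\mu2D+\frac8\mu N^2 .
\end{equation}
This implies the third inequality of \eqref{eq:DN}. If $\Lambda\xi=0$, then
\[
\frac8\mu\Vert N\xi\Vert^2=\frac{8}{\mu\theta^2}\Vert Q\xi\Vert^2\le\frac1{100}\ip{\xi,(\mu D+\lambda w)\xi},
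\]
so \eqref{eq:opt} forces $w\xi=0$. Thus $u$ is isometric on the support of $w$, and $N=(z^*z)^{1/2}$.

The third inequality of \eqref{eq:DN} gives $\Pi^2=yN^{-1}DN^{-1}y^*\le C(\theta\Pi+yy^*)$. Hence $\sum(\Pi^2)_{ii}\le C(\theta^2/\lambda+1)\le C$. Substituting this in \eqref{eq:flip} and \eqref{eq:g0} proves \eqref{eq:g}.

Finally, the derivative of $J$ in a direction $\dot V$ is $2\re\tau(\dot V^*G)$, where
\[
G=\sum x_iV\gamma_i+\sqrt\rho\,G_1-V(\lambda+2\lambda w).
\]
Here $\Vert G_1\Vert\le K$, and $\Vert\gamma\Vert_{rc}\le C$ by \eqref{eq:b} and \eqref{eq:g}. Optimality among contractions gives $G=V|G|$. Therefore $V(\lambda+2\lambda w+|G|)=\sum x_iV\gamma_i+\sqrt\rho\,G_1$, and \eqref{eq:Vx} follows.
\end{proof}

\subsection{Regularity of maximizers.}

\begin{lem}\label{lem:reg}
There is a maximizer for which $V$ and $u$ are differentiable, $u^*u=1$, $uu^*\A=\A$, and
\[
\nn{\partial e}\le K,\qquad\nn{\partial V}+\nn{\partial(u^*\A)}\le K\rho^{-1/2}.
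\]
\end{lem}

\begin{proof}
We first express the problem in terms of $e$. Put
\[
f=e+\rho,\qquad Z(e)_j=\Phi(ex_je),\qquad Q_0(e)=\beta\Phi(e)+\lambda/2 .
\]
The column $\iota=\binom{V^*}{\sqrt\rho}f^{-1/2}$ is an isometry, and we let it act entrywise on tuples. Then $\A=\iota f^{1/2}B$, $z=\iota f^{1/2}Z(e)V$ and $Q=V^*Q_0(e)V$. In the variable $U=\iota^*uV^*$ we find $\max_uJ=\mathscr P(e)+\mathscr B(e)$, where
\begin{align*}
\mathscr P(e)&=\pm\ip{exe,Z(e)}-\mu\tau(e\Phi(e))-\nu\tau((e\Phi(e))^2)-\lambda\tau(e+e^2),\\
\mathscr B(e)&=\max_{U^*U\le e}\Big[2\theta\re\ip{U,f^{1/2}Z(e)}+\tau((e-U^*U)Q_0(e))\Big].
\end{align*}
Introduce a positive multiplier for the constraint $U^*U\le e$, and apply the minimax theorem on a large ball of $L^2(\M)^d$. This gives
\begin{equation}\label{eq:dual}
\mathscr B(e)=\inf_{O\in\M,\ O\ge Q_0(e)}\Big[\tau(Oe)+\theta^2\sum_j\tau\big(Z(e)_jfZ(e)_jO^{-1}\big)\Big].
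\end{equation}

Take a maximizer with $\tau(e)\le K$. By Lemma \ref{lem:EL}, $U^*U=e$ and $U=f^{1/2}Z(e)VN^{-1}V^*$. Hence $W=f^{1/2}U$ satisfies $\Vert W\Vert_{rc}\le1/\lambda$. Let $e_t,f_t,U_t,W_t$ be the images of $e,f,U,W$ under $\alpha_t$, and put $\bar e=Ee_t$ and $\Delta=e_t-\bar e$. We shall use $\bar e$ as a competitor.

Choose $O$ which attains the infimum \eqref{eq:dual} for $\bar e$ to within $t^2$. Set $L=\theta Z(\bar e)O^{-1}$, so that $\Vert L\Vert_{rc}\le1/\lambda$, and $\eta=\nn{U_t-f_t^{1/2}L}$. Expanding $\nn{(U_t-f_t^{1/2}L)O^{1/2}}^2$ gives
\begin{equation}\label{eq:low}
F(T)\ge\mathscr P(\bar e)+\mathscr B(\bar e)\ge\mathscr P(\bar e)+2\theta\re\ip{W_t,Z(\bar e)}+\frac\lambda2\eta^2-t^2 .
\end{equation}
Moreover,
\[
\nn{W_t^\perp}\le\nn{W_t-(\bar e+\rho)L}\le2\eta+\nn\Delta/\lambda .
\]

On the other hand, $F(T)$ equals $\mathscr P(e_t)+2\theta\re\ip{W_t,Z(e_t)}$ computed with $\alpha_t(x)$ in place of $x$. The gradient of this expression in $x$ is a polynomial in $x,e_t,W_t,W_t^*$. Its $L^2$-norm is at most $K$, and its component in $L^2_0$ has norm at most $K(\nn\Delta+\eta)$. By Lemma \ref{lem:path}(ii),
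\begin{equation}\label{eq:up}
F(T)\le\mathscr P(e_t)+2\theta\re\ip{W_t,Z(e_t)}+Kt(\nn\Delta+\eta)+Kt^2 .
\end{equation}

We compare the right-hand sides of \eqref{eq:low} and \eqref{eq:up}. Since $E(e_txe_t)=\bar ex\bar e+E(\Delta x\Delta)$ and $\nn{(e_txe_t)^\perp}\le2\nn\Delta$, the estimate \eqref{eq:T} shows that for every tuple $b$ in $\N\cap L^2$,
\[
|\ip{b,Z(e_t)-Z(\bar e)}|\le2\delta\nn{b^\perp}\nn\Delta+\delta\Vert b\Vert_{rc}\nn\Delta^2 .
\]
We apply this to $b=W_t$, and to $b=e_txe_t+\bar ex\bar e$, which handles the first term of $\mathscr P$. Next, $\nn{\Phi(\Delta)}\le\delta\nn\Delta$, and $e\mapsto\tau(epep)$ is convex for $p\ge0$. So passing from $e_t$ to $\bar e$ increases $\tau(e\Phi(e))$ and $\tau((e\Phi(e))^2)$ by at most $C\delta\nn\Delta^2$. It preserves $\tau(e)$ and decreases $\tau(e^2)$ by $\nn\Delta^2$. Altogether,
\[
\lambda\nn\Delta^2+\frac\lambda2\eta^2\le\frac{C\delta}\lambda(\nn\Delta^2+\eta^2)+Kt(\nn\Delta+\eta)+Kt^2 .
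\]
Thus $\nn\Delta+\eta\le Kt$. The square root is $L^2$-Lipschitz with constant $\rho^{-1/2}$ on operators $\ge\rho$, so $\nn{U_t^\perp}\le K\rho^{-1/2}t$. Hence $e$ and $U$ are differentiable, with $\nn{\partial e}\le K$ and $\nn{\partial U}+\nn{\partial f^{1/2}}\le K\rho^{-1/2}$.

Choose a column $v\in B(\Kk)^d$ which is a unitary $\Kk\to\Kk^d$. Replace $V$ by $U^*v$, and $u$ by $\iota v$, with $\iota$ formed from the new $V$. This changes neither $e$ nor $U$, so the new pair is a maximizer. It has $u^*\A=v^*f^{1/2}B$, and all the assertions follow.
\end{proof}

\subsection{A choice of gauge.}
Fix a maximizer as in Lemma \ref{lem:reg}. For a bounded skew-adjoint $h\in L^2_0$, put $V_t=\alpha_t(V)\exp(th)$. Let $w_t,y_t,D_t,\A_t,z_t,N_t$ be the corresponding objects, formed with $\alpha_t(x)$. Then $z_t=u_tN_t$ for the isometry
\[
u_t=\binom{\exp(-th)\alpha_t(u^1)}{\alpha_t(u^2)}\exp(th).
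\]
A dot now denotes the $L^2$-derivative at $t=0$. We put
\[
c=\dot y=\partial y+yh-hy,\qquad a=u^*\A c,
\]
so that $\A c=ua$. The elements $c,a,\dot w,\dot\A$ are continuous affine functions of $\dot V=\partial V+Vh$.

\begin{lem}\label{lem:gauge}
There is a sequence of such elements $h$ along which $\dot V$ converges in $L^2$, and for which the limits satisfy
\[
a=a^*,\qquad\nn{\dot V}\le K\rho^{-1/2},\qquad\nn{\dot\A}\le2\nn c+K\sqrt\rho\,(1+\nn c).
\]
Along this sequence, $\limsup\nn{\dot uN^{1/2}}\le C\lim\nn{\dot\A}$.
\end{lem}

\begin{proof}
On the skew-adjoint part of $L^2_0$ consider the seminorm $\Vert h\Vert_N=\nn{N^{1/2}h}$. By \eqref{eq:DN}, $\nn{Vh}^2\le\lambda^{-1}\Vert h\Vert_N^2$. For skew-adjoint $\omega\in L^2_0$,
\[
\re\ip{\omega,a}=\re\ip{\omega,u^*\A\,\partial y}+\re\ip{\omega,Nh}-\re\ip{\omega,u^*\A(hy)} .
\]
The element $\partial N=u^*\A\,\partial y+\partial(u^*\A)y$ is self-adjoint. So the first term on the right equals $-\re\ip{\omega,\partial(u^*\A)y}$, and is bounded by $K\rho^{-1/2}\Vert\omega\Vert_N$. Since $B(hy)_j=\Phi(Vy_jhV^*)V$, the last term is bounded by
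\[
2\delta\nn{V\omega}\nn{Vh}\le\tfrac12\Vert\omega\Vert_N\Vert h\Vert_N .
\]
By the Lax--Milgram lemma, there is $h_\infty$ in the separated completion, with $\Vert h_\infty\Vert_N\le K\rho^{-1/2}$, such that
\begin{equation}\label{eq:LM}
|\re\ip{\omega,a}|\le2\Vert\omega\Vert_N\Vert h-h_\infty\Vert_N
\end{equation}
for all $h$ and $\omega$. Letting $h\to h_\infty$ gives the first two assertions.

For the third, put $k=\dot VV^*$ and $b_i=V^*x_i\dot V$, so that $c_i=V^*(\partial x_i)V+b_i+b_i^*$. Since $\sum\tau(b_i^2)=\tau(k\Phi(k))$, the estimate \eqref{eq:T} gives
\[
2\nn b^2\le(\nn c+K)^2+2\delta\nn k^2 .
\]
Also $k+k^*=\partial e$ and $\tau(k^2)=\tau((V^*\dot V)^2)$. Hence, by \eqref{eq:Vx},
\[
\nn k^2\le\nn{\partial e}^2+\nn{V^*\dot V}^2\le K+C\lambda^{-2}\nn b^2 .
\]
As $\delta=\lambda^3$, these inequalities give $\nn{\dot Vy}\le\nn k\le K(1+\nn c)$. Therefore $\nn{\dot B}\le K(1+\nn c)$, while $\nn{\dot A}\le2\nn c$.

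Finally, $\dot uN+u\dot N=\dot z=ua+\dot\A y$. Here $u^*\dot u$ is skew-adjoint and $\dot N$ is self-adjoint. Pairing with $\dot u$ gives
\[
\nn{\dot uN^{1/2}}^2=\re\ip{u^*\dot u,a}+\re\ip{\dot u,\dot\A y}\le\nn{\dot uN^{1/2}}\big(2\Vert h-h_\infty\Vert_N+C\nn{\dot\A}\big),
\]
by \eqref{eq:LM} and $D\le CN$.
\end{proof}

\subsection{Some second-order identities.}
For a bounded $\zeta\in L^2_0$, put
\[
R_t=(1+t\zeta^*)(1+t^2E(\zeta\zeta^*))^{-1/2},\qquad\sigma=\zeta+\zeta^*,\qquad r=c-y\zeta-\zeta^*y .
\]
Since $E(R_t^*R_t)=1$, Lemma \ref{lem:F}(ii) applies to $Y=V_tR_t$. For a term $\Psi$ of $J$, let $\Psi_t$ be its value at the resulting data and the unchanged isometry $u$, and put $\Psi''=\lim_{t\to0}(\Psi_t-\Psi)/t^2$. The last term of $J$ vanishes throughout.

For $X\in\{y_i,w,D\}$, expanding $R_t$ gives $E(R_t^*X_tR_t)=EX_t+t^2X^\#+o(t^2)$ in $L^1$, where
\begin{equation}\label{eq:sharp}
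X^\#=E\Big(\dot X\zeta^*+\zeta\dot X+\zeta X\zeta^*-\tfrac12\zeta\zeta^*X-\tfrac12X\zeta\zeta^*\Big).
\end{equation}
The same expansion holds for $E(X_tR_t)$ when $X=x_iV$, with $X^\#=E(\dot X\zeta^*-\frac12X\zeta\zeta^*)$. Now expand a word in $X_t=EX_t+X_t^\perp$. Terms with one factor $X_t^\perp$ have trace zero, and terms with three or more are $o(t^2)$. Hence replacing $X^1_t,\dots,X^l_t$ by the new data changes $\tau(X^0X^1_t\cdots X^l_t)$, where $X^0\in\M$, by
\begin{equation}\label{eq:Ito}
t^2\Big[\sum_i\tau(X^0\cdots(X^i)^\#\cdots X^l)-\sum_{i<j}\tau(X^0\cdots\dot X^i\cdots\dot X^j\cdots X^l)\Big]+o(t^2).
\end{equation}

The coefficient of $t^2$ is continuous in $(\dot V,\zeta)\in L^2\times L^2$. We may therefore use it for the limit $\dot V$ of Lemma \ref{lem:gauge} and for any $\zeta\in L^2_0$, by approximation. The next lemma is understood in this sense, with a lower limit in (v).

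\begin{lem}\label{lem:var}
Put $\Sigma=\nn{D^{1/2}\sigma D^{1/2}}$. Then:
\begin{enumerate}
\item[(i)] $\tau(D)''\le-\nn r^2+4\delta\nn\zeta^2$;
\item[(ii)] $\tau(w+w^2)''\le9\nn\zeta^2$;
\item[(iii)] $\tau(D^2)''\le6\nn r^2-\frac12\Sigma^2$;
\item[(iv)] $|\Cr(y)''|\le4\nn r\nn{A(c-y\zeta)}+C\delta(\nn c^2+\nn\zeta^2)$;
\item[(v)] $2\re\tau(u^*z)''\ge2\re\ip{\zeta,a}-\ip{\zeta,N\zeta}-\mathscr E$, where
\[
\mathscr E=C(\nn c^2+\nn{y\zeta}^2+\delta\nn\zeta^2)+K\sqrt\rho\,(1+\nn c^2+\nn\zeta^2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The tuple $(y_t,w_t)$ has the same mixed traces as $(y,w)$, so \eqref{eq:Ito} computes the left-hand sides of (i)--(iv). For a square it reads
\begin{equation}\label{eq:sq}
2\tau(XX^\#)-\nn{\dot X}^2=-\nn{r_X}^2+\tau(\sigma X\sigma X),\qquad r_X=\dot X-X\zeta-\zeta^*X .
\end{equation}
With \eqref{eq:T} this proves (i). Since $\tau(w^\#)=\tau(\sigma r_w)+\tau(\sigma^2w)$, it also gives
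\[
\tau(w+w^2)''\le\nn\sigma\nn{r_w}-\nn{r_w}^2+2\nn\sigma^2\le9\nn\zeta^2,
\]
which is (ii).

For (iii), a direct expansion of \eqref{eq:sharp} shows that
\[
\sum_iE(R_t^*y_{t,i}R_t)^2=E(R_t^*D_tR_t)-t^2\sum_iE\big((r_i+\sigma y_i)(r_i+\sigma y_i)^*\big)+o(t^2).
\]
Using \eqref{eq:sq} with $X=D$, we get
\[
\tau(D^2)''\le\Sigma^2-2\nn{D^{1/2}(r+\sigma y)}^2\le\Sigma^2-2(\Sigma-\nn{D^{1/2}r})^2\le6\nn r^2-\tfrac12\Sigma^2 .
\]

For (iv), put $\xi=c-y\zeta=r+\zeta^*y$. By \eqref{eq:Ito},
\[
\Cr(y)''=-4\ip{\xi,A\xi}+4\sum_j\tau((Ay)_j\zeta y_j\zeta^*)-2\sum_{i,j}\tau(c_iy_jc_iy_j).
\]
The last two sums are controlled by \eqref{eq:T}. So is $A(\zeta^*y)_j=\sum_iy_i(y_j\zeta^*)y_i$, which has $L^2$-norm at most $\delta\nn\zeta$ as a tuple. This proves (iv).

For (v), we use that $u$ and $u_t$ are isometries:
\[
\re\tau(u^*z_t)=\tau(N)-\tfrac12\nn{(u_t-u)N_t^{1/2}}^2 .
\]
Combining this with \eqref{eq:Ito}, we find that $\re\tau(u^*z)''$ is the real part of
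\begin{multline*}
\tau(u^*\A y^\#)+\sum_i\tau(g_iy_i^\#)-\tau(u^*\dot\A c)-\sum_{i,j}\tau(c_ic_jH_{ij})-\tfrac12\nn{\dot uN^{1/2}}^2\\
+\sqrt\rho\sum_{i,j}\tau\Big(\big[(x_iV)^\#y_j+x_iVy_j^\#-(x_iV)^{\displaystyle\cdot}\,c_j\big]\,y_i(u^2_j)^*\Big).
\end{multline*}
In the first term, the summands $c\zeta^*-\frac12y\zeta\zeta^*$ of $y^\#$ give $\ip{\zeta,a}-\frac12\ip{\zeta,N\zeta}$. We bound everything else.
\begin{itemize}
\item The rest of the first term, and the second term, are bounded by
\[
C(\nn{y\zeta}\nn c+\nn{y\zeta}^2+\delta\nn\zeta^2).
\]
This follows from \eqref{eq:b} and \eqref{eq:g}, with \eqref{eq:T} for the summand $\zeta y\zeta^*$.
\item The next three terms are bounded by $C(\nn c^2+\nn{\dot\A}^2)$, by \eqref{eq:g} and Lemma \ref{lem:gauge}.
\item The last term is bounded by $K\rho(1+\nn{\dot V}+\nn c+\nn\zeta)(\nn c+\nn\zeta)$, because $\Vert yu^{2*}\Vert\le C\sqrt\rho$.
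\end{itemize}
The bounds on $\dot V$ and $\dot\A$ in Lemma \ref{lem:gauge} now give (v).
\end{proof}

\subsection{Monotonicity.}

\begin{prop}\label{prop:mono}
For all sufficiently small $\rho$ and all $T\ge0$,
\[
\liminf_{s\downarrow0}\frac{F(T+s)-F(T)}s\ge-K\sqrt\rho .
\]
\end{prop}

\begin{proof}
Since $-\log\cos t\sim t^2/2$, Lemma \ref{lem:F}(ii) shows that the left-hand side is at least $2J''$. Take $\dot V$ as in Lemma \ref{lem:gauge}, and put
\[
\zeta=(N+\beta)^{-1}a,\qquad\G=\ip{\zeta,(N+\beta)\zeta}\ge\beta\nn\zeta^2 .
\]
Then $2\re\ip{\zeta,a}-\ip{\zeta,N\zeta}\ge\G$ and $\A(c-y\zeta)=u(a-N\zeta)=\beta u\zeta$. So the main term in Lemma \ref{lem:var}(iv) is at most
\[
4\beta\nn r\nn\zeta\le\frac\mu4\nn r^2+\frac{16}{100}\theta\G .
\]
Also $6\nu=\mu/4$, $9\lambda\nn\zeta^2\le\frac9{100}\theta\G$ and $\nn c\le\nn r+2\nn{y\zeta}$. Adding the five estimates of Lemma \ref{lem:var}, we get
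\begin{multline}\label{eq:total}
J''\ge\frac\mu2\nn r^2+\frac\nu2\Sigma^2+\frac34\theta\G-C\theta(\nn r^2+\nn{y\zeta}^2)\\
-C\delta\nn\zeta^2-K\sqrt\rho\,(1+\nn r^2+\nn\zeta^2).
\end{multline}

It remains to absorb $\theta\nn{y\zeta}^2$. By \eqref{eq:DN}, $\nn{y\zeta}^2\le C(\theta\G+\nn a^2)$. Let $\pi$ be the joint spectral measure of the vector $a$ for left and right multiplication by $N$. It is symmetric, because $a=a^*$. We have $\G=\int(s+\beta)^{-1}d\pi(s,s')$, and since $N^2\le2D$,
\[
4\Sigma^2\ge\nn{N\sigma N}^2=\int\Big(\frac{ss'}{s+\beta}+\frac{ss'}{s'+\beta}\Big)^2d\pi(s,s').
\]
Splitting the total mass of $\pi$ according to whether $\min(s,s')<\theta^{1/3}$ gives
\[
\nn a^2\le4\theta^{1/3}\G+4\theta^{-2/3}\Sigma^2 .
\]
Hence $\theta\nn{y\zeta}^2\le C\theta^{1/3}(\theta\G+\Sigma^2)$. By the choice of $m$, and for small $\rho$, the first three terms of \eqref{eq:total} absorb all the others except $-K\sqrt\rho$.
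\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $F$ is continuous, Lemma \ref{lem:F}(i) and Proposition \ref{prop:mono} give
\[
\pm\Cr(P(S))-2\mu\le F(0)\le F(T_1)+KT_1\sqrt\rho=KT_1\sqrt\rho .
\]
Let $\rho\to0$. We have shown that, for $0<\mu\le1/2$, the bound $\eps(x)\le\delta^2=10^{-24}\mu^{12m+6}$ implies $|\Cr(x)|\le2\mu$. As $|\Cr(x)|\le1$ always holds, the theorem follows with $\kappa=1/(12m+6)$.
\end{proof}

\section{Some applications.}\label{sec:app}

\subsection{Approximate transport.}

\begin{cor}\label{cor:W}
Let $x$ be a self-adjoint $d$-tuple in any tracial von Neumann algebra, with $\sum x_i^2\le1$. Then every self-adjoint $d$-tuple $Y$ in $\LF$ satisfies
\[
4\,d_W(x,Y)\ge|\Cr(x)|-C_0\eps(x)^\kappa .
\]
Theorem \ref{thm:main}, and hence this inequality, remain true if $\LF$ is replaced by a tracial inductive limit of algebras which embed into $\LF$.
\end{cor}

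\begin{proof}
On tuples with $\sum x_i^2\le1$, the function $\Cr$ is $4$-Lipschitz for $\nn\cdot$. This follows by telescoping, since $\xi\mapsto\sum x_j\xi x'_j$ is a contraction of $L^2$ for any two such tuples.

In a coupling of $x$ and $Y$, let $x'$ be the conditional expectation of $x$ onto $W^*(Y)$. Then $\nn{x-x'}\le\nn{x-Y}$ and $\eps(x')\le\eps(x)$, and Theorem \ref{thm:main} applies to $x'$. For an inductive limit, use the conditional expectations onto the terms of the limit.
\end{proof}

\subsection{$q$-deformed free group factors.}

\begin{proof}[Proof of Theorem \ref{thm:q}]
We have $X_i=\ell_i+\ell_i^*$, where the $q$-creation operators satisfy $\Vert\sum\ell_i\ell_i^*\Vert\le b:=(1-|q|)^{-1}$ (see \cite{BS,Nou}). Hence $\sum X_i^2\le4bd$, and
\[
\eps(X)\le2\Big\Vert\sum\ell_i\otimes X_i^{op}\Big\Vert\le2\sqrt b\,\sqrt{4bd}.
\]
Moreover $\tau(X_iX_jX_iX_j)=q+2\delta_{ij}$. So $x=X/\sqrt{4bd}$ satisfies
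\[
\sum x_i^2\le1,\qquad\eps(x)\le d^{-1/2},\qquad\Cr(x)=\frac{(1-|q|)^2}{16}\Big(q+\frac2d\Big).
\]
If $C_1$ is large enough, then $|\Cr(x)|-C_0\eps(x)^\kappa\ge|q|(1-|q|)^2/32$. Apply Corollary \ref{cor:W} and multiply by $\sqrt{4bd}$.
\end{proof}

\subsection{Almost commuting unitaries.}
To a symmetric family $a$ of $m$ unitaries, associate the tuple $x$ of the real and imaginary parts of the $a_i/\sqrt m$. Then $\sum x_i^2=1$ and $\eps(x)=1-\gamma(a)$. Let $x'$ be associated with a second family $b$. Applying Theorem \ref{thm:main} to $x$, to $x'$ and to $(x,x')/\sqrt2$, we obtain
\begin{equation}\label{eq:unit}
\Big|\frac1{mm'}\sum_{i,j}\tau(a_ib_ja_i^*b_j^*)\Big|\le3C_0\max(1-\gamma(a),1-\gamma(b))^\kappa .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:solid}]
We may assume that $\gamma(a),\gamma(b)>0$. Choose $L\ge1$ with $3C_0e^{-\kappa L}\le1/2$, and put $k=\lceil L/\gamma(a)\rceil$ and $l=\lceil L/\gamma(b)\rceil$. The words of length $k$ in $a$ form a symmetric family with $1-\gamma=(1-\gamma(a))^k\le e^{-L}$. The same bound holds for the words of length $l$ in $b$.

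By \eqref{eq:unit}, the mean square of the $L^2$-norms of the commutators of these words is at least $1$. Each such commutator is a sum of $kl$ commutators $[a_i,b_j]$, multiplied on both sides by unitaries. The triangle inequality gives the theorem with $c_0=1/(4L^2)$.
\end{proof}

\subsection{A hyperbolic group.}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Choose $d$ with $3C_0(\sqrt{2d-1}/d)^\kappa<3/4$. There are arbitrarily large finite quotients $G$ of $\mathbb F_d$ whose Cayley graphs have girth $l+1\ge c_d\log|G|$ \cite{Margulis}. Form the product of two copies of such a graph, and delete each open square independently with probability $1/8$.

A pair of non-backtracking paths of length $l$ spans $l^2$ distinct squares. So the expected number of pairs all of whose squares survive is at most $|G|^2(2d)^{2l}(7/8)^{l^2}$, which tends to zero. By Markov's inequality, for large $G$ there is an outcome $\mathscr X$ with no such pair, in which at least $3/4$ of the squares survive.

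The links of $\mathscr X$ are simple bipartite graphs, so its universal cover $\tilde{\mathscr X}$ is CAT(0). A flat plane in $\tilde{\mathscr X}$ would be a union of squares, and would produce a surviving pair of paths. By the flat plane theorem \cite[III.H.1.5]{BH}, $\Gamma=\pi_1(\mathscr X)$ is hyperbolic.

Moving along the labelled horizontal and vertical edges defines permutations $a_i^{\pm1}$ and $b_j^{\pm1}$ of the vertices of $\tilde{\mathscr X}$. They commute with $\Gamma$, and so are unitaries in $M_{|G|^2}(L(\Gamma))$. The trace of a word in them is the proportion of vertices that it fixes. Mapping $\tilde{\mathscr X}$ to the product of two trees shows that the $a_i$ are free Haar unitaries, and so are the $b_j$. By Kesten's formula, both symmetric families have $1-\gamma=\sqrt{2d-1}/d$. The left-hand side of \eqref{eq:unit} is at least $3/4$, because of the surviving squares.

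Thus $M_{|G|^2}(L(\Gamma))$ does not embed into $\LF$. Since $M_{|G|^2}(\LF)\cong\LF$ \cite{VDN}, neither does $L(\Gamma)$.
\end{proof}

\section{Open questions.}

\begin{enumerate}
\item Our exponent $\kappa$ is small. Can one take $\kappa=1$, as in the amenable case?
\item There is a gap between the range of \cite{GS} and that of Theorem \ref{thm:q}. For which $(q,d)$ does transport exist? Does its existence imply that $\Gamma_q(\mathbb R^d)$ is a free group factor?
\item Is the Wasserstein closure of the set of push-forwards of semicircle laws described by a family of inequalities like that of Theorem \ref{thm:main}?
\item For which hyperbolic groups $\Gamma$ does $L(\Gamma)$ embed into $\LF$? In particular, what happens for cocompact lattices in $SO(n,1)$ when $n$ is large?
\end{enumerate}

\end{document}
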